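\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\N}{{\cal N}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent {\bf Proof\,\ }}{\hfill\mbox{\ $\Box$} \smallskip}

\begin{document}

\title{A polynomially superlinear lower bound for\\ parametric minimum spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct graphs with $k$ nodes and $n$ edges, with edge weights linear in
one parameter, whose minimum spanning tree changes $\Omega(nk^{1/25})$ times.
The construction works for all $2k\le n\le k(k-1)/2$. The previous lower bound
was $\Omega(n\log k)$, and the known upper bound is $O(nk^{1/3})$.
We also show that the weight of the bottleneck edge between two given nodes can
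have $\Omega(nk^{1/27})$ breakpoints, which improves $\Omega(n\alpha(k))$ and
answers a question of Eppstein. For series-parallel graphs we obtain the lower
bound $n2^{\Omega(\sqrt{\log n})}$ for both problems.
\end{abstract}

\section{Introduction}

The parametric minimum spanning tree is a basic object of parametric and kinetic
optimization~\cite{G79,FSE96,AEGH98}. Each edge $e$ of a connected graph has a
weight $w_e(x)$ that is linear in a real parameter $x$, and the minimum spanning
tree $T(x)$ goes through a sequence of {\em transitions} as $x$ increases.
Following Katoh and Tokuyama~\cite{KT01}, we write $h_k(n)$ for the largest
possible number of transitions in a graph with $k$ nodes and $n$ edges. We
require the graph to be simple and the lines $y=w_e(x)$ to be in general
position. The same question can be asked for any matroid. For a uniform matroid
it is the problem of the complexity of the $k$-level in an arrangement of lines.

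Gusfield~\cite{G79} proved $h_k(n)=O(nk^{1/2})$ in 1979, and Dey~\cite{Dey98}
improved this to $O(nk^{1/3})$. Dey's bound is valid for all matroids of rank $k$
on $n$ elements, and Eppstein~\cite{E98} constructed matroids that attain it.
For graphs, however, the lower bounds have remained almost linear. Eppstein
proved $\Omega(n\alpha(k))$, where $\alpha$ is the inverse Ackermann
function~\cite{E98}, and much later $\Omega(n\log k)$~\cite{E23}.

The question left by these bounds is whether $h_k(n)$ is nearly linear. It
matters for algorithms as well. All transitions can be listed in $O(kn\log n)$
time~\cite{FSE96}, or in sublinear time per transition~\cite{AEGH98}. Katoh and
Tokuyama~\cite{KT01}, and then Chan~\cite{Chan05}, designed algorithms that find
extreme values of the longest edge of $T(x)$ without listing the transitions.
It was not known whether the list itself could have more than $nk^{o(1)}$ entries.

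We show that it can. For all $2k\le n\le k(k-1)/2$, we prove
\[
h_k(n)=\Omega(nk^{1/25})
\]
(Theorem~\ref{thm:mst}). In particular, no algorithm lists all transitions in
nearly linear time, and the spanning tree polytope of the complete graph on $k$
nodes has a planar projection with $\Omega(k^{2.04})$ vertices.

Next, we consider the longest edge on the path of $T(x)$ between two fixed nodes.
Its weight is a piecewise linear function of $x$. The $\Omega(n\log k)$
construction does not apply to this function, and Eppstein~\cite{E23} asked
whether the lower bound $\Omega(n\alpha(k))$ on its number of breakpoints can be
improved. We improve it to $\Omega(nk^{1/27})$ (Theorem~\ref{thm:bottleneck}).

Finally, the $\Omega(n\log n)$ bound of~\cite{E23} holds for planar graphs of
treewidth two, a class that our main construction does not cover. For this class
we give a separate bound of $\Omega(n2^{\sqrt{2\log_2 n}}/\sqrt{\log n})$, for
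both problems (Theorem~\ref{thm:sp}).

We use several earlier ideas. Cutting a row of corners with a single line is the
basic step in the constructions of many halving lines by T\'oth~\cite{Toth01}
and Nivasch~\cite{Niv08}, and Theorem~\ref{thm:sp} is an adaptation of their
recursion. From Eppstein~\cite{E98,E23} we take the use of series and parallel
composition as maximum and minimum, the use of steep lines to localize an edge,
and the idea of packing sparse examples into a dense graph. The new ingredient
is a recursive network with many inputs and outputs. Like a barrel shifter, it
connects each input to an output whose position depends on digits of $x$. It
allows the cutting step to be repeated with a constant factor of growth per
round, whereas the factor in~\cite{Toth01,Niv08} increases exponentially with the
number of the round.

\section{Preliminaries}

\subsection{Exchanges and bottleneck functions}

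Graphs may have parallel edges unless they are called simple. Paths do not
repeat nodes. We identify an edge $e$ with the line $y=w_e(x)$, so an edge has a
slope and passes below, through or above a point $p=(x_p,y_p)$. The words
``below'' and ``above'' are always meant strictly. Let $G[p]$ be the subgraph of
$G$ obtained by deleting the edges above $p$.

Let $e$ and $f$ be edges of different slopes that meet at $p$. We call $\{e,f\}$
an {\em exchange} if
\begin{itemize}
\item some cycle consists of $e$, $f$ and edges below $p$, and
\item some cut consists of $e$, $f$ and edges above $p$.
\end{itemize}

\begin{lemma}\label{lem:exchange}
If a connected simple graph with $k$ nodes and $n$ edges has $B$ exchanges, then
$h_k(n)\ge B$.
\end{lemma}
\begin{proof}
An exchange is defined by strict inequalities, so it survives a small
perturbation of the weights. Perturb them so that all slopes are distinct and
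different pairs of lines cross at different $x$-coordinates. Near the crossing
of an exchange, the lighter of its edges is the lightest edge of a cut and
belongs to $T(x)$. The other is the heaviest edge of a cycle and does not. Hence
each exchange gives its own transition.
\end{proof}

For two nodes $u$ and $v$, the {\em bottleneck function} is
\[
\beta(x)=\min_{\pi}\max_{e\in\pi}w_e(x),
\]
where $\pi$ ranges over the $u$--$v$ paths. It is the weight of the longest edge
between $u$ and $v$ in $T(x)$. A nonempty set $D$ of edges through $p$ is
{\em decisive} at $p$ if some $u$--$v$ path consists of $D$ and edges below $p$,
and every $u$--$v$ path in $G[p]$ contains $D$.

\begin{lemma}\label{lem:decisive}
Let $D$ be decisive at $p$ in a finite graph. There is a neighborhood $J$ of
$x_p$ such that, after any sufficiently small perturbation of the weights,
$\beta(x)=\max_{e\in D}w_e(x)$ for all $x\in J$.
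\end{lemma}
\begin{proof}
If $J$ and the perturbation are small, then on $J$ the edges that were below $p$
are lighter than all edges of $D$, and those that were above $p$ are heavier.
One $u$--$v$ path consists of $D$ and lighter edges, and every $u$--$v$ path
contains $D$ or a heavier edge.
\end{proof}

\subsection{Packing sparse graphs into dense graphs}

It will suffice to construct sparse examples. The next lemma is a variant of the
packing lemma of~\cite{E23} that also handles bottleneck functions. We use the
following theorem~\cite{SS78}.

\begin{theorem}[Sauer and Spencer]
Two simple graphs on $N$ nodes whose maximum degrees satisfy
$2\Delta_1\Delta_2<N$ have edge-disjoint copies in the complete graph on $N$
nodes.
\end{theorem}

\begin{lemma}\label{lem:pack}
Let $k\ge16$ and $2k\le n\le k(k-1)/2$. Let $G_0$ be a connected loopless graph
with at most $k/4$ edges and with $B$ exchanges. Then some connected simple graph
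with $k$ nodes and $n$ edges has at least $Bn/(20k)$ exchanges. The same
statement holds with breakpoints of a bottleneck function in place of exchanges.
\end{lemma}
\begin{proof}
Rescale $x$ so that all exchanges and breakpoints occur in the interior of
$I=[-1/4,1/4]$. Call a new edge {\em light} if its weight is a constant smaller
than all weights of $G_0$ on $I$. Replace each node of degree $c$ by a path of
$c$ nodes joined by light edges, and attach one of the original edges to each of
these nodes. This preserves the exchanges, and the bottleneck function on $I$.
The new graph $G_1$ is simple, has maximum degree at most $3$, and has at most
$\lfloor k/2\rfloor$ nodes and $3k/4$ edges.

Put $q=\lceil n/(20k)\rceil$. Since
$2\cdot3\cdot3(q-1)<0.45k\le\lfloor k/2\rfloor$, we can place $q$ edge-disjoint
copies of $G_1$, one after another, on $\lfloor k/2\rfloor$ of the $k$ nodes.
In the bottleneck case, take two unused nodes $u$ and $v$. For each copy, join
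them to its two designated nodes by paths of two light edges through further
unused nodes, and regard these paths as parts of the copy. This takes
$2q+2\le k/2$ nodes. Each copy has at most $k$ edges and $qk+k-1\le n$, so we can
add extra edges to obtain a connected simple graph with exactly $n$ edges.

Give the edge $e$ of the $i$-th copy the linear weight
\[
w_e(x-i)+L\bigl((x-i)^2-x^2\bigr),
\]
where $L$ is large, and then give the extra edges a sufficiently large constant
weight. On the interval $i+I$, all edges of the $i$-th copy are lighter than all
other edges, and their weights are the translated original weights plus a common
linear function. So each of these $q$ disjoint intervals contains $B$ exchanges,
or $B$ breakpoints.
\end{proof}

\section{Many transitions of a minimum spanning tree}

We first describe the idea. Consider a line, called the trunk, that cuts off the
tips of five V-shapes standing in a row. In a graph, this is an edge in series
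with five parallel branches of two edges each. The bottleneck function follows
the left side, the trunk and the right side of each V in turn, so $11$ edges
produce $15$ linear pieces. We want to gain this factor $15/11$ repeatedly, by
building a smaller row of V-shapes on each piece.

For this purpose, the three kinds of lines in the smaller rows are supplied by
slightly tilted copies of the whole picture. The obstacle is that two trunks of
different slopes meet only once, whereas they ought to meet in each of the five
V-shapes. We therefore use many vertical translates of the picture at the same
time, and let each branch lead to the translate of the next trunk that fits it.
The main task is to prove that the resulting connections between translates
create no shortcuts.

\subsection{Shifting networks}

Fix an integer $d\ge1$, and let $\Sigma=\{-8,-4,0,4,8\}$. A {\em network} is an
undirected graph with linear edge weights that has an {\em input} $\inn(z)$ and
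an {\em output} $\out(z)$ for every real {\em index} $z$. These nodes are all
distinct and are called {\em terminals}. Networks are infinite; we pass to a
finite subgraph in Section~\ref{sec:count}.

For $j=d,d-1,\ldots,0$, we define a network $\N_j(s,t,b)$ for all real $s,t,b$
with
\begin{equation}\label{eq:range}
|s|,|t|<6^{j+1}/5 .
\end{equation}
The network $\N_d(s,t,b)$ is a matching: for each $z$, it has an edge of weight
$sx+z+b$ between $\inn(z)$ and $\out(z)$.

For $1\le j\le d$, the network $\N_{j-1}(s,t,b)$ is made from eleven disjoint
{\em parts}, namely the trunk $P_0$ and two parts for each $a\in\Sigma$:
\begin{align*}
P_0&=\N_j(s,\ s-6^j,\ b),\\
P_{-1,a}&=\N_j(s-6^j,\ s+6^j,\ b_{-1,a}),\\
P_{1,a}&=\N_j(s+6^j,\ t,\ b_{1,a}).
\end{align*}
Here
\[
b_{g,a}=b-31^jgs-186^j\,(ga+g^2/2).
\]
Note that $186=6\cdot31$ and $b_{0,a}=b$. The parts satisfy (\ref{eq:range}),
because $6^j/5+6^j=6^{j+1}/5$. The inputs of $\N_{j-1}(s,t,b)$ are those of
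$P_0$. For all $z$ and all $a\in\Sigma$, we identify
\begin{itemize}
\item output $z$ of $P_0$ with input $z$ of $P_{-1,a}$;
\item output $z$ of $P_{-1,a}$ with input $z$ of $P_{1,a}$;
\item output $z$ of $P_{1,a}$ with output $z+(s-t)31^ja$ of $\N_{j-1}(s,t,b)$.
\end{itemize}
No two nodes of the same part become identified.

Now fix $\sigma=(\sigma_1,\ldots,\sigma_d)\in\Sigma^d$, and put
$X_j=\sum_{i>j}31^i\sigma_i$. For each $z$ we define a path in $\N_j(s,t,b)$,
called a {\em route}, that leads
\begin{equation}\label{eq:route}
\mbox{from}\quad\inn(z)\quad\mbox{to}\quad\out\bigl(z+(s-t)X_j\bigr).
\end{equation}
Thus each terminal is an end of exactly one route. The routes of $\N_d$ are its
edges. In $\N_{j-1}(s,t,b)$, the {\em $a$-track} from $\inn(z)$ follows a route
of $P_0$, then a route of $P_{-1,a}$, and then a route of $P_{1,a}$. We call
these its {\em legs} and label them $g=0,-1,1$, respectively. By
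(\ref{eq:route}) for the parts, leg $g$ starts at the input of its part with
index
\begin{equation}\label{eq:leg}
z-6^jgX_j ,
\end{equation}
and the track ends at
\begin{equation}\label{eq:track}
\out\bigl(z+(s-t)(X_j+31^ja)\bigr).
\end{equation}
The routes of $\N_{j-1}(s,t,b)$ are its $\sigma_j$-tracks. They satisfy
(\ref{eq:route}), since $X_j+31^j\sigma_j=X_{j-1}$.

\subsection{Heights of routes}

In addition to $\sigma$, fix $\gamma\in\{-1,0,1\}^d$, and consider the parameter
value
\[
x^*=\sum_{i=1}^d31^i(\sigma_i+\gamma_i).
\]
Informally, $\sigma_i$ selects a V-shape at scale $31^i$, and $\gamma_i$ selects
one of its three pieces. The {\em height} of a route is the largest weight of its
edges at $x^*$. Put
\[
Y_j=X_j+\sum_{i\le j}31^i(\sigma_i+\gamma_i),\qquad
\xi_j=\sum_{i<j}31^{i-j}(\sigma_i+\gamma_i).
\]
Then $Y_d=x^*$ and $Y_0=X_0$. For $1\le j\le d$ we have
\begin{equation}\label{eq:Y}
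Y_j-X_j=31^j(\sigma_j+\gamma_j+\xi_j),\qquad
Y_{j-1}=Y_j-31^j\gamma_j,\qquad |\xi_j|<\frac{3}{10},
\end{equation}
where the inequality follows from $|\sigma_i+\gamma_i|\le9$.

\begin{lemma}\label{lem:height}
There are numbers $C_0,\ldots,C_d$, depending only on $\sigma$ and $\gamma$, such
that the route from $\inn(z)$ in $\N_j(s,t,b)$ has height
\[
sY_j+z+b+C_j .
\]
Exactly one of its edges attains this height, and the slope of that edge is
$s+\sum_{i>j}6^i\gamma_i$.
\end{lemma}
\begin{proof}
For $j=d$ this holds with $C_d=0$. Assume it for $j$, and consider
$\N_{j-1}(s,t,b)$. Put $\hat s=s/6^j$, so that $|\hat s|<1/5$. By
(\ref{eq:leg}) and (\ref{eq:Y}), leg $g$ of the $a$-track from $\inn(z)$ has
height
\begin{align}
H(z,a,g)&=(s+6^jg)Y_j+(z-6^jgX_j)+b_{g,a}+C_j\nonumber\\
&=sY_j+z+b+C_j
 +186^j\Bigl(g(\sigma_j-a+\gamma_j+\xi_j-\hat s)-\frac{g^2}{2}\Bigr).
\label{eq:H}
\end{align}
Let $a=\sigma_j$. Then (\ref{eq:H}) is a concave quadratic function of $g$ with
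its maximum at $\gamma_j+\xi_j-\hat s$. Since $|\xi_j-\hat s|<1/2$, the only
integer maximizer is $g=\gamma_j$. The height of the route is therefore
\[
H(z,\sigma_j,\gamma_j)
=sY_{j-1}+z+b+C_j+186^j(\gamma_j^2/2+\gamma_j\xi_j),
\]
and we set $C_{j-1}=C_j+186^j(\gamma_j^2/2+\gamma_j\xi_j)$. The heaviest edge of
the route is that of leg $\gamma_j$. By induction it is unique and has slope
$s+6^j\gamma_j+\sum_{i>j}6^i\gamma_i$.
\end{proof}

\subsection{Isolation of routes}

The following lemma excludes shortcuts. For the sake of the induction, it also
covers routes that lie somewhat lower than the threshold $y$.

\begin{lemma}\label{lem:isolation}
Let $y$ be real, and let $\rho$ be a route of $\N_j(s,t,b)$ of height at least
$y-31\cdot186^j$. Let $\pi$ be a path in $\N_j(s,t,b)$ from an end of $\rho$ to
another terminal, such that all edges of $\pi$ have weight at most $y$ at $x^*$.
Then $\pi=\rho$.
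\end{lemma}
\begin{proof}
The statement is clear for the matching $\N_d$. Assume it for $j$, and let $\rho$
be the route from $\inn(z)$ in $\N_{j-1}(s,t,b)$. Its height $h$ satisfies
\begin{equation}\label{eq:h}
h\ge y-31\cdot186^{j-1}=y-186^j/6 .
\end{equation}

Call the terminals of the eleven parts {\em junctions}, and call the routes of
the parts {\em links}. A junction is an end of exactly one link in each part
that contains it. Let $u_0,u_1,u_2,u_3$ be the junctions on $\rho$, in order from
the input. The only links at $u_0$ and $u_2$ are legs of $\rho$. At each of $u_1$
and $u_3$ there is one further link for every $a\in\Sigma\setminus\{\sigma_j\}$.
For such an $a$, consider the $a$-track that starts at $u_0$ and the $a$-track
that ends at $u_3$. (They coincide if $s=t$.) The last two legs of either track
form a {\em detour}. Every further link at $u_1$ or $u_3$ belongs to a detour,
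and the only links at the middle junction of a detour are its two legs.

We compare the heights of these links with $h$. Put $\delta=\sigma_j-a$,
$\hat s=s/6^j$ and $\hat t=t/6^j$. By (\ref{eq:track}), the two tracks start at
the indices
\[
z'=z+186^j(\hat s-\tau)\delta,\qquad \tau\in\{\hat s,\hat t\},
\]
and in both cases $|\hat s|,|\tau|<1/5$. Since $h=H(z,\sigma_j,\gamma_j)$,
formula (\ref{eq:H}) gives $H(z',a,g)=h+186^j\Delta$, where
\begin{equation}\label{eq:Delta}
\Delta=\delta(g+\hat s-\tau)+(g-\gamma_j)(\xi_j-\hat s)-\frac{(g-\gamma_j)^2}{2}.
\end{equation}
With $\delta=0$, this formula also describes the legs of $\rho$. We draw two
conclusions.

\smallskip
(i) {\em The induction hypothesis applies to every leg of $\rho$ and of every
detour.} Indeed, $|\delta|\le16$ gives
$|\Delta|\le16\cdot\frac75+2\cdot\frac12+2<26$. By (\ref{eq:h}), each of these
legs has height greater than $y-31\cdot186^j$.

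\smallskip
(ii) {\em Every detour has a leg of height greater than $y$.} Suppose that
$\delta>0$, and hence $\delta\ge4$. Take $g=1$, and put
$l=1-\gamma_j\in\{0,1,2\}$. Since $1+\hat s-\tau>0$, we have
\begin{align*}
\Delta&\ge4-4\tau+(4-l)\hat s+l\xi_j-\frac{l^2}{2}\\
&>4-\frac45-\frac{4-l}{5}-\frac{3l}{10}-\frac{l^2}{2}
 =\frac{12}{5}-\frac{l}{10}-\frac{l^2}{2}\ \ge\ \frac15 .
\end{align*}
If $\delta<0$, the same bound holds for $g=-1$, because (\ref{eq:Delta}) is
unchanged when $\delta,g,\gamma_j,\xi_j,\hat s,\tau$ are all negated. As
$1/5>1/6$, the claim follows from (\ref{eq:h}).

\smallskip
Now cut $\pi$ at its junctions. Each piece lies in one part and joins two
terminals of that part. By (i), a piece that starts at one of $u_0,\ldots,u_3$,
or at the middle junction of a detour, is a link. Suppose that $\pi$ leaves
$\rho$. The first piece that does so is then a leg of a detour, and it ends at
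the middle junction of this detour. That junction is not a terminal of
$\N_{j-1}(s,t,b)$, so $\pi$ continues, and it must continue along the other leg.
By (ii), $\pi$ contains an edge of weight greater than $y$, a contradiction.
Hence $\pi$ stays on $\rho$. The only terminals on $\rho$ are its ends, so
$\pi=\rho$.
\end{proof}

\subsection{Counting the transitions}\label{sec:count}

We now connect $r$ networks in series. In this section $r=2$ is enough; larger
values are used in Section~\ref{sec:bottleneck}.

\begin{proposition}\label{prop:main}
For all integers $d\ge1$ and $r\ge2$, there are a graph $M$ with at most
$5r^2\,2046^d$ edges, disjoint sets $A$ and $Z$ of its nodes, and a set $S$ of
$r\,2790^d$ points in the plane with the following properties. The graph $M$ is
a union of paths $\rho_p$, $p\in S$, each of which leads from $A$ to $Z$ and has
no inner node in $A\cup Z$. Each $\rho_p$ is divided into $r$ sections by nodes
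$v_0\in A$, $v_1,\ldots,v_{r-1}$, $v_r\in Z$, so that:
\begin{enumerate}
\item[(a)] The $i$-th section has exactly one edge $e_i$ through $p$, and its
other edges are below $p$. The slopes of $e_1,\ldots,e_r$ are distinct.
\item[(b)] Every path in $M[p]$ from one of $v_0,\ldots,v_r$ to a node of
$A\cup Z$ is a subpath of $\rho_p$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take the networks $\N_0\bigl((i-1)/r,\,i/r,\,0\bigr)$ for $i=1,\ldots,r$. They
satisfy (\ref{eq:range}). Identify each output of a network with the input of the
same index in the next one. Choose
\[
\sigma\in\Sigma^d,\qquad\gamma\in\{-1,0,1\}^d,\qquad
z\in\{1/r,\,2/r,\,\ldots,\,186^d\}.
\]
To this triple we assign the point $p=(x^*,z+C_0)$, and the path $\rho_p$ that
starts at input $z$ of the first network and follows the routes for $\sigma$
through all $r$ networks. These routes are its sections. Let $M$ be the union of
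all these paths, and let $A$ and $Z$ consist of their first and last nodes.

The fifteen possible sums $\sigma_i+\gamma_i$ are distinct modulo $31$. Hence
$x^*$ determines $\sigma$ and $\gamma$, and then $y_p$ determines $z$. So we
obtain $15^d\cdot r\,186^d=r\,2790^d$ distinct points.

By (\ref{eq:route}), $\rho_p$ enters the $i$-th network at index
$z-(i-1)X_0/r$. Since $Y_0=X_0$, Lemma~\ref{lem:height} shows that the $i$-th
section has height $z+C_0=y_p$. This height is attained by a single edge, whose
slope is $(i-1)/r+\sum_j6^j\gamma_j$. This proves (a).

To prove (b), cut the given path at the terminals of the $r$ networks. By
Lemma~\ref{lem:isolation} with $j=0$ and $y=y_p$, a piece that starts at some
$v_i$ is a section of $\rho_p$, and thus ends at $v_{i-1}$ or $v_{i+1}$. Hence all
pieces are sections.

It remains to count the edges. The $r$ networks are composed of $r\,11^d$
matchings of the form $\N_d$, each with one edge per index. By (\ref{eq:leg}),
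the index of an edge on $\rho_p$ has the form
\[
z-\frac{i-1}{r}X_0-\sum_{j=1}^{d}6^jg_jX_j,\qquad g_j\in\{-1,0,1\}.
\]
This is a multiple of $1/r$. We have $X_d=0$ and $|X_j|<9\cdot31^d$, so the index
differs from $z$ by less than $9\cdot31^d\sum_{j=0}^{d-1}6^j<2\cdot186^d$. It
therefore lies strictly between $-2\cdot186^d$ and $3\cdot186^d$. Thus $M$ uses at
most $5r\,186^d$ edges of each matching, and $11\cdot186=2046$.
\end{proof}

The number of points grows faster than the number of edges:
\begin{equation}\label{eq:exponent}
\frac{2790}{2046}=\frac{15}{11},\qquad
\Bigl(\frac{15}{11}\Bigr)^{25}>4.7^5>2046 .
\end{equation}

\begin{theorem}\label{thm:mst}
There is a constant $c>0$ such that $h_k(n)\ge c\,nk^{1/25}$ for all sufficiently
large $k$ and all $n$ with $2k\le n\le k(k-1)/2$.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:main} with $r=2$, and identify all nodes of $A\cup Z$.
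We obtain a connected loopless graph $G_0$ with at most $20\cdot2046^d$ edges.

Let $p\in S$. In $G_0$, the path $\rho_p$ is a cycle consisting of $e_1$, $e_2$
and edges below $p$. Let $U$ be the set of nodes reachable from $v_1$ in
$M[p]-\{e_1,e_2\}$. By (b), $U$ is disjoint from $A\cup Z$. Each of $e_1$ and
$e_2$ has exactly one end in $U$, since edges of $\rho_p$ below $p$ connect one
end to $v_1$ and the other to $A\cup Z$. All other edges leaving $U$ are above
$p$. So $\{e_1,e_2\}$ is an exchange of $G_0$.

An exchange determines its crossing point. Hence $G_0$ has at least
$2\cdot2790^d$ exchanges, which is more than $(2046^d)^{26/25}$ by
(\ref{eq:exponent}). If $d$ is the largest integer with $20\cdot2046^d\le k/4$,
this number is $\Omega(k^{26/25})$. The theorem follows from
Lemmas~\ref{lem:pack} and~\ref{lem:exchange}.
\end{proof}

\section{Bottleneck edge length between two nodes}\label{sec:bottleneck}

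\subsection{General graphs}

Many points of $S$ lie above one another, whereas the breakpoints of a bottleneck
function lie on one $x$-monotone curve. We can make the curve visit all of $S$ at
a cost of two edges per point. To pay for these edges, we take $r$ large and
create $r-1$ breakpoints at each point.

\begin{theorem}\label{thm:bottleneck}
There is a constant $c>0$ such that, for all sufficiently large $k$ and all $n$
with $2k\le n\le k(k-1)/2$, some connected simple graph with $k$ nodes and $n$
edges has a bottleneck function with at least $c\,nk^{1/27}$ breakpoints.
\end{theorem}
\begin{proof}
Let $K=(15/11)^d$, and apply Proposition~\ref{prop:main} with
$r=\lceil K\rceil\ge2$. Transform all points and lines by the shear
$(x,y)\mapsto(x+\eta y,y)$. For small $\eta>0$, this preserves the relations
``below'', ``through'' and ``above'', keeps distinct slopes distinct, and gives
the points of $S$ distinct $x$-coordinates.

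Identify the nodes of $Z$ into one node $v$, and add a node $u$. For each
$p\in S$, join $u$ to the first node of $\rho_p$ by a {\em gate}: a new path of
two edges with weights
\[
y_p-1+W(x-x_p)\qquad\mbox{and}\qquad y_p-1-W(x-x_p).
\]
Both edges are below $p$. We choose $W$ so large that, for every other point of
$S$, one of the two edges is above that point. Let $G_0$ be the resulting graph.
A $u$--$v$ path in $G_0[p]$ must begin with the gate of $p$. It cannot enter a
second gate, which would lead back to $u$. By (b), the rest of the path is
$\rho_p$. Together with (a), this shows that $\{e_1,\ldots,e_r\}$ is decisive at
$p$.

Now lower each line by $\theta\lambda^2$, where $\lambda$ is its slope and
$\theta>0$ is small. The lines $e_1,\ldots,e_r$ become distinct tangents of the
parabola $y=y_p+(x-x_p)^2/(4\theta)$. Their upper envelope therefore has $r-1$
breakpoints, whose $x$-coordinates tend to $x_p$ as $\theta\to0$. By
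Lemma~\ref{lem:decisive}, for small $\theta$ the bottleneck function of $G_0$ has
at least
\[
(r-1)|S|=(r-1)\,rK\,2046^d\ge K^3\,2046^d/2
\]
breakpoints. Since $K\le r\le2K$, the number of edges of $G_0$ is at most
\[
5r^2\,2046^d+2|S|\le28K^2\,2046^d .
\]
Denote the right-hand side by $E_d$. By (\ref{eq:exponent}) we have
$E_d\le28K^{27}$, so the number of breakpoints is at least
$KE_d/56=\Omega(E_d^{28/27})$. The sequence $E_d$ is geometric, so the largest
$d$ with $E_d\le k/4$ has $E_d=\Omega(k)$. Lemma~\ref{lem:pack} completes the
proof.
\end{proof}

\subsection{Series-parallel graphs}

Without the shifting networks, the cutting step can still be iterated in the
manner of T\'oth~\cite{Toth01} and Nivasch~\cite{Niv08}. This uses only series
and parallel compositions, so the graphs are planar and have treewidth at most
two.

\begin{theorem}\label{thm:sp}
There are simple series-parallel graphs with at most $n$ edges whose minimum
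spanning tree has $\Omega(n2^{\sqrt{2\log_2n}}/\sqrt{\log n})$ transitions. The
same bound holds for the number of breakpoints of a bottleneck function.
\end{theorem}
\begin{proof}
Consider a series-parallel graph between $u$ and $v$ with $m$ edges, each colored
red or blue. A {\em corner} is a point at which a red edge and a blue edge of
different slopes form a decisive pair. Distinct corners have distinct
$x$-coordinates, because they lie on the graph of $\beta$. Given $B$ corners and
an integer $q\ge1$, we construct a graph with $qm+3B$ edges and at least $2qB$
corners.

Compose $q$ copies of the graph in parallel. In the $i$-th copy, raise the red
lines by $i\epsilon$ and lower the blue lines by $i\epsilon$. For each of the $B$
corners $p$, with red edge $e$ and blue edge $f$, put $\mu=(w_e+w_f)/2$ and
$\nu=(w_e-w_f)/2$. Append in series a bundle of three parallel edges with weights
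\[
\mu(x)+\epsilon/4,\qquad y_p+1+W(x-x_p),\qquad y_p+1-W(x-x_p).
\]
The last two edges are above $p$. Choose $W$ so large that, for each of the other
$B-1$ corners, one of these two edges is below that corner. Then choose
$\epsilon>0$ sufficiently small.

Consider the $2q$ points $p'$ on the first edge of the bundle of $p$ at which
$\nu(x)+i\epsilon=\pm\epsilon/4$ for some $i\in\{1,\ldots,q\}$. They tend to $p$
as $\epsilon\to0$, so the copies of edges below $p$ are below $p'$, and likewise
for edges above $p$. The $l$-th copies of $e$ and $f$ have weights
$\mu\pm(\nu+l\epsilon)$. For $l=i$, one of them passes through $p'$ and the other
is below $p'$. For $l\ne i$, one of them is above $p'$. Since $\{e,f\}$ is
decisive at $p$, a path with no edge above $p'$ can cross the parallel
composition only in the $i$-th copy, and it uses that copy of both $e$ and $f$.
It must also use the first edge of the bundle of $p$, while every other bundle
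has an edge below $p'$. Thus a copied edge and a bundle edge of different slopes
form a decisive pair at $p'$. We color all copied edges red and all bundle edges
blue, and obtain $2qB$ corners.

Start with two crossing edges in series, so that $m_0=2$ and $B_0=1$, and use
$q=2^i$ in round $i$. Then $m_i=2^im_{i-1}+3B_{i-1}$ and $B_i=2^{i+1}B_{i-1}$,
which gives
\[
B_i=2^{i(i+3)/2},\qquad \frac{m_i}{B_i}=\frac{2+3i/2}{2^i}.
\]
Let $i$ be the largest integer with $m_i\le n/3$, so that
$i=\sqrt{2\log_2n}+O(1)$. In round $i$, increase $q$ as far as possible without
exceeding $n/3$ edges. This does not increase the ratio of edges to corners, and
it leaves at least $n/6$ edges. Hence there are $\Omega(n2^i/i)$ corners. To make
the graph simple, put each edge in series with a new edge that is below all these
corners. The pairs remain decisive, so the corners are breakpoints of $\beta$ by
Lemma~\ref{lem:decisive}.

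For the spanning tree, add an edge $uv$ below all these corners. It closes the
path of a decisive pair $\{e,f\}$ at $p$ into a cycle. Before this addition, the
portion of the path between $e$ and $f$ is connected to neither $u$ nor $v$ in
$G[p]-\{e,f\}$, since otherwise a $u$--$v$ path in $G[p]$ would avoid $e$ or $f$.
Its component therefore defines a cut that consists of $e$, $f$ and edges above
$p$. So every corner gives an exchange, and hence a transition after the
perturbation in the proof of Lemma~\ref{lem:exchange}.
\end{proof}

\section{Concluding remarks}

We have shown that the number of transitions per edge can grow as a power of the
number of nodes, but we have not determined this power. For graphs with $O(k)$
edges, the worst-case number of transitions lies between $\Omega(k^{1.04})$ and
$O(k^{4/3})$. The constants of our networks were chosen to keep the inequalities
short, and we do not expect the exponent $1/25$ to be optimal. In the other
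direction, a recent preprint~\cite{OAI26} gives a power saving over Dey's bound
for halving lines. It would be interesting to obtain such a saving for graphic
matroids.

Our arguments leave two further cases open. One is whether planar graphs admit a
polynomially superlinear lower bound. The other is the complexity of the
trajectory of the longest edge of the whole tree $T(x)$, the spanning bottleneck
edge of~\cite{KT01}. Theorem~\ref{thm:bottleneck} does not apply to this
trajectory, because our subgraphs $G_0[p]$ connect $u$ to $v$ but need not connect
all the nodes.

\end{document}
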